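\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cut}[1]{\left\Vert #1\right\Vert_{\mathrm{cut}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sd}{\mathcal{S}_{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{superconvergence for free and c-free sums in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper we show that, up to an analytic change of variables, the
multivariate free central limit theorem reaches its limit after finitely many
steps. Consider a standardized sum of free $d$-tuples in a tracial von Neumann
algebra. If the length of each summand is below an absolute constant, then the
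$C^{*}$-algebra generated by the sum is also generated by a free semicircular
system, which is close to the sum in operator norm. In particular, the sum
generates the free group factor $L(\mathbb{F}_{d})$. The summands need not be
regular or identically distributed, and the constant does not depend on $d$.
We deduce entropic central limit theorems with no finiteness assumption on the
entropy, and the norm convergence of densities in the multivariate c-free
central limit theorem.
\end{abstract}

\subjclass[2020]{Primary: 46L54; Secondary: 46L53, 46L10, 60F05.}

\keywords{Superconvergence; Free group factors; Free transport; c-free convolution.}

\maketitle

\section{Introduction}

The weak limits of sums of small free random variables were determined by
Bercovici and Pata \cite{BP} and by Chistyakov and G\"{o}tze \cite{CG}. Wang
\cite{Wang} obtained the corresponding theory for the conditionally free
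(c-free) variables of Bo\.{z}ejko, Leinert and Speicher \cite{BLS}. Free sums
in fact converge far better than weakly. Bercovici and Voiculescu \cite{BV}
discovered that a standardized sum of sufficiently small bounded free variables
is supported on an interval, on which it has a density close to the semicircle
density and analytic in the interior, however singular the summands may be.
This phenomenon is called superconvergence. In one variable it has been
extended to unbounded summands and to other limit laws \cite{WangLocal,BWZ},
and it yields the entropic central limit theorem \cite{WangLocal}.

Voiculescu's central limit theorem also holds for tuples of noncommuting
variables. Here the limit is a free semicircular system $s=(s_{1},\ldots,s_{d})$,
which generates the free group factor $L(\mathbb{F}_{d})$ when $d\geq2$. Rates
of convergence for Cauchy transforms and for the distributions of polynomials
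were found in \cite{Speicher,BM}, and couplings which are close in norm appear
in \cite{JL}. The convergence of the non-microstates free entropy was studied in
\cite{FN,CFM} for summands of finite free Fisher information. These results
measure the distance to the limit. They do not say that the joint law of a
finite sum becomes regular, and they do not identify the algebra it generates.

Our purpose is to prove superconvergence in several variables. A noncommutative
law has no Lebesgue density, and its place will be taken by an invertible change
of variables. Let $X$ be any bounded selfadjoint $d$-tuple in a tracial von
Neumann algebra, with mean zero and identity covariance, and let $S_{n}$ be the
normalized sum of $n$ free copies of $X$. We show that, as soon as
\[
n\geq C\,\Vert X_{1}^{2}+\cdots+X_{d}^{2}\Vert,
\]
the tuple $S_{n}$ has exactly the law of a norm convergent series
\[
s+n^{-1/2}P_{1}(s)+n^{-1}P_{2}(s)+\cdots
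\]
with polynomial terms, and that this series generates $C^{*}(s)$. Hence
$C^{*}(S_{n})\cong C^{*}(s)$ and $W^{*}(S_{n})\cong L(\mathbb{F}_{d})$. The
constant $C$ is absolute, and the statement is false with $C=1$. The tuple $X$
may be commutative, or it may generate an algebra which is not Connes embeddable
\cite{MIP}. As in \cite{BV}, the summands are allowed to have different laws,
but they must be bounded.

The closest earlier result is the free monotone transport theorem of Guionnet
and Shlyakhtenko \cite{GS}; see also \cite{DGS,JLS}. It gives such isomorphisms
for a tuple whose conjugate variables are known to be power series close to the
identity. For a free sum, even the existence of conjugate variables is part of
the problem. We prove a different transport theorem, whose hypothesis involves
only free cumulants and is independent of the dimension. From \cite{DGS,JLS} we
take the idea of integrating a vector field along a path of laws. The vector
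field is found by inverting the Gram matrix of Anshelevich's free Appell
polynomials \cite{Appell}, with the help of a classical cancellation argument
\cite{CSV}. Cumulant expansions have also been used recently, for another
purpose, to bound free Fisher information; see \cite{Jekel}.

Section 2 introduces the Appell polynomials and the norm in which all our
estimates are made. In Section 3 we prove the transport theorem (Theorem 3.4)
and the superconvergence theorem (Theorem 3.6), which is our main result.
Section 4 gives applications to free entropy and to $q$-Gaussian algebras.
Section 5 treats c-free sums.

\section{Setting and Basic Properties}

We use \cite{NS} as a general reference for free cumulants. All algebras are
unital, and the trace of a tracial $W^{*}$-probability space is faithful and
normal. The letter $C$ denotes an absolute constant, and $C_{r}$ a constant
depending only on $r$. Their values may change from line to line.

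\subsection{Laws and Appell polynomials}

Fix $d\geq1$. For a word $w=i_{1}\cdots i_{m}$ in the letters $1,\ldots,d$, write
$|w|=m$, $w^{*}=i_{m}\cdots i_{1}$, and $Y_{w}=Y_{i_{1}}\cdots Y_{i_{m}}$ for any
$d$-tuple $Y$. A \emph{tensor of order} $m$ is a complex function on the words of
length $m$. Its $m$ arguments are its \emph{legs}, and $|c|$ denotes the
Euclidean norm of a tensor $c$.

A \emph{law} is a unital linear functional $\lambda$ on the algebra
$\mathbb{C}\langle x_{1},\ldots,x_{d}\rangle$; positivity is not required. Its
free cumulants form a function $\kappa$ on nonempty words, whose restriction to
words of length $m$ is a tensor $\kappa_{m}$. For a selfadjoint tuple in a
tracial $W^{*}$-probability space, $\kappa$ is \emph{cyclic} and
\emph{Hermitian}:
\[
\kappa(vw)=\kappa(wv),\qquad\kappa(w^{*})=\overline{\kappa(w)}.
\]
We call $\kappa$ \emph{standard} if it is cyclic and Hermitian, $\kappa(i)=0$,
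and $\kappa(ij)=\delta_{ij}$.

The \emph{free Appell polynomials} $A_{w}$ of a law $\lambda$ are defined by
\begin{equation}
x_{w}=\sum_{w=a_{0}i_{1}a_{1}\cdots i_{l}a_{l}}
\lambda(x_{a_{0}})\cdots\lambda(x_{a_{l}})\,A_{i_{1}\cdots i_{l}},\label{eq:app}
\end{equation}
where $l\geq0$, the $i_{j}$ are letters, and the $a_{j}$ are possibly empty
words, called the \emph{gaps}. The term with $l=|w|$ is $A_{w}$, and the others
involve shorter words. Thus the system is triangular and has a unique solution,
whatever its left side is. For a tensor $c$, put $A(c)=\sum_{v}c(v)A_{v}$ and
\begin{equation}
(\Gamma^{\kappa}c)(w)=\sum_{v}c(v)
\sum_{\substack{v=v_{1}\cdots v_{l}\\ w=w_{1}\cdots w_{l}}}
\kappa(v_{1}w_{1}^{*})\cdots\kappa(v_{l}w_{l}^{*}).\label{eq:gram}
\end{equation}
The inner sum runs over all $l\geq0$ and all factorizations of $v$ and $w$ into
$l$ nonempty words. The next lemma is essentially contained in \cite{Appell}.

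\begin{lem}
Let $Y$ be a $d$-tuple with law $\lambda$ in a noncommutative probability space
$(\mathcal{A},\tau)$, and denote by $k$ the multilinear free cumulants of $\tau$.
\begin{enumerate}
\item For $z\in\mathcal{A}$ and $w=i_{1}\cdots i_{m}$, we have
$\tau(zA_{w}(Y))=k(z,Y_{i_{1}},\ldots,Y_{i_{m}})$.
\item For every tensor $c$, we have $\lambda(A(c)A_{w^{*}})=(\Gamma^{\kappa}c)(w)$.
\end{enumerate}
\end{lem}

\begin{proof}
Sort the partitions in the moment-cumulant formula for $\tau(zY_{w})$ according
to the block containing $z$. This gives
\[
\tau(zY_{w})=\sum_{w=a_{0}i_{1}a_{1}\cdots i_{l}a_{l}}
\lambda(x_{a_{0}})\cdots\lambda(x_{a_{l}})\,k(z,Y_{i_{1}},\ldots,Y_{i_{l}}),
\]
and (1) follows by comparison with (\ref{eq:app}).

In the formula for $\lambda(x_{v}x_{w^{*}})$, consider the blocks which meet both
$v$ and $w^{*}$. They select a subword of $v$ and a subword of $w$. They are
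nested, so their total contribution is the inner sum of (\ref{eq:gram}) for these
subwords. Every other block lies in a single gap of $v$ or of $w^{*}$, and these
blocks contribute the moments of the gaps. Now (2) follows by applying
(\ref{eq:app}) to both factors and using triangularity.
\end{proof}

\subsection{The cut norm}

Place the legs of a tensor $T$ of order at least two on a circle. For a nonempty
proper arc $I$ of legs, let $T[I]$ be the matrix whose rows are indexed by the
legs in $I$ and whose columns are indexed by the other legs. Define
\[
\cut{T}=\max_{I}\Vert T[I]\Vert,
\]
where the norm on the right is the operator norm. Rotating or reversing the legs
does not change $\cut{T}$. The \emph{contraction} of two tensors along $j$ legs
is
\[
(S\frown_{j}T)(uw)=\sum_{|v|=j}S(uv)T(v^{*}w).
\]

\begin{lem}
If $S$ and $T$ have orders $p$ and $q$, and $1\leq j<\min\{p,q\}$, then
\[
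\cut{S\frown_{j}T}\leq\cut{S}\cut{T}.
\]
\end{lem}

\begin{proof}
The legs of $S\frown_{j}T$ form two nonempty arcs $\alpha$ and $\beta$, which
come from $S$ and $T$ respectively. Let $\gamma$ be the set of contracted legs,
and let $I$ be a nonempty proper arc of $\alpha\cup\beta$. If $I\subset\alpha$,
then
\[
(S\frown_{j}T)[I]=S[I]\,\bigl(1_{\alpha\setminus I}\otimes T[\gamma]\bigr),
\]
up to the ordering of the indices. By symmetry and transposition, this settles
every case in which $I$ or its complement lies in $\alpha$ or in $\beta$.
Otherwise, $I$ has one end inside $\alpha$ and the other inside $\beta$. The sets
$\alpha\cap I$ and $\beta\setminus I$ are then nonempty arcs, and
\[
(S\frown_{j}T)[I]=\bigl(S[\alpha\cap I]\otimes1_{\beta\cap I}\bigr)
\bigl(1_{\alpha\setminus I}\otimes T[\gamma\cup(\beta\cap I)]\bigr).\qedhere
\]
\end{proof}

By rotation, the lemma applies to contraction along any arc of legs, provided
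that each tensor keeps at least one leg. This proviso is what keeps $d$ out of
our estimates.

For $r\geq1$, let $\E_{r}$ be the Banach space of sequences $f=(f_{m})_{m\geq1}$,
with $f_{m}$ of order $m+1$, such that
\[
N_{r}(f)=\sum_{m}r^{m}\cut{f_{m}}<\infty.
\]
We write the entries of $f_{m}$ as $f(i,w)$, $|w|=m$. The first leg is the
\emph{root}, and $m$ is the \emph{degree}. The element $\one$ is given by
$\one(i,j)=\delta_{ij}$ in degree one, and it vanishes in other degrees.

Similarly, $\F_{r}$ is the space of sequences $u=(u_{m})_{m\geq0}$, with $u_{m}$
of order $m$, such that $N_{r}(u)=\sum_{m}r^{m}|u_{m}|<\infty$. For $m\geq1$, the
tensor $(i,w)\mapsto\delta_{i1}u_{m}(w)$ has cut norm $|u_{m}|$. Therefore an
estimate on $\E_{r}$ for a linear operation which does not touch the root holds
on $\F_{r}$ as well. Such operations are understood to leave $u_{0}$ unchanged.

\subsection{Wick series}

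Let $s=(s_{1},\ldots,s_{d})$ be a free semicircular system with mean zero and
variance one. Denote by $\Sd$ the $C^{*}$-algebra it generates, and by $\tau$
its trace. For a tensor $c$ of order $m$, let $W(c)=A(c)(s)$, where $A$ refers
to the law of $s$. Elements $W(c)$ of different orders are orthogonal, and
$\tau(W(c)^{*}W(c))=|c|^{2}$. We need Bo\.{z}ejko's inequality and the product
formula, both of which can be found in \cite[Section 5.3]{BS}:
\begin{equation}
\Vert W(c)\Vert\leq(m+1)|c|,\qquad
W(c)W(c^{\prime})=\sum_{j=0}^{\min\{m,m^{\prime}\}}W(c\frown_{j}c^{\prime}),\label{eq:wick}
\end{equation}
where $c^{\prime}$ has order $m^{\prime}$. For $r>1$, it follows that $W$ extends
to a map $\F_{r}\rightarrow\Sd$ of norm at most $C_{r}$. Each $f\in\E_{r}$ defines
a tuple $Y_{i}^{f}=W(f(i,\cdot))$, not necessarily selfadjoint, and
\begin{equation}
\Bigl\Vert\sum_{i}a_{i}Y_{i}^{f}\Bigr\Vert\leq C_{r}|a|\,N_{r}(f),
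\qquad a\in\mathbb{C}^{d}.\label{eq:Yf}
\end{equation}

By iteration of (\ref{eq:wick}), a product of $m$ elements $W(\cdot)$ of orders
$n_{1},\ldots,n_{m}$ is a sum over \emph{diagrams}. A diagram is a noncrossing
partition of $m$ consecutive groups of $n_{1},\ldots,n_{m}$ points into pairs and
singletons, such that no pair lies within a group and no singleton lies between
two paired points. The corresponding term is obtained by contracting the paired
legs and applying $W$. A diagram is determined by the number of points in each
group which are paired to the left. Hence
\begin{equation}
\sum_{\text{diagrams}}r^{\#\text{singletons}}
\leq r^{n_{1}+\cdots+n_{m}}(1-r^{-2})^{-(m-1)},\qquad r>1.\label{eq:count}
\end{equation}

Regard the groups as the vertices of a graph whose edges are the pairs. We call a
diagram \emph{open} if every connected component contains a singleton. Given
sequences $c$ and $f$ of rooted tensors, we define $c\circ f$ as follows.
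Contract the $m$ non-root legs of $c_{m}$, in order, with the roots of
$f_{n_{1}},\ldots,f_{n_{m}}$. Contract the remaining legs of these $m$ tensors
according to an open diagram. Finally, sum over $m$, over
$n_{1},\ldots,n_{m}\geq1$, and over all open diagrams. The root of each term is
the root of $c_{m}$, and its degree is the number of singletons.

\begin{lem}
Let $r>1$, $f\in\E_{r}$, and $R=r+(1-r^{-2})^{-2}N_{r}(f-\one)$. For $c\in\E_{R}$,
the series defining $c\circ f$ converges absolutely in $\E_{r}$, and
\begin{equation}
N_{r}(c\circ f)\leq N_{R}(c).\label{eq:comp}
\end{equation}
Moreover, if $A$ refers to the law of $Y^{f}$, then
\begin{equation}
Y_{i}^{c\circ f}=\sum_{m}A(c_{m}(i,\cdot))(Y^{f}).\label{eq:eval}
\end{equation}
The same assertions hold for $c\in\F_{R}$.
\end{lem}

\begin{proof}
We first make the following claim. Suppose that $f_{n_{1}},\ldots,f_{n_{m}}$ are
attached, by means of an open diagram, to $m$ consecutive legs of a tensor $T$
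which has at least one other leg. Then the result has cut norm at most
$\cut{T}\prod_{j}\cut{f_{n_{j}}}$.

We use induction on $m$, the case $m=0$ being trivial. Choose a group which
contains a singleton, say the $j$th. No pair passes over this group. Deleting it
leaves a diagram on the left and a diagram on the right, in which the partners of
the deleted points have become singletons. Both diagrams are open, because each
of their components either was a component before or has gained a singleton.
Attach these two diagrams to $T$, using the induction hypothesis. It remains to
contract $f_{n_{j}}$ with some of the last singletons of the left diagram, with
the $j$th of the chosen legs of $T$, and with some of the first singletons of the
right diagram. These legs form an arc, and they are matched in reverse order with
an arc around the root of $f_{n_{j}}$. The tensor $f_{n_{j}}$ keeps its singleton,
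and $T$ keeps its additional leg. So Lemma 2.2 proves the claim.

Now write $f=\one+g$ and expand. Let $J\subset\{1,\ldots,m\}$ be the set of
positions at which $g$ is chosen. The groups outside $J$ consist of one point
each, and no two of them are paired in an open diagram. We may thus merge each
maximal run of them into one group. At most $2|J|+1$ groups remain. By the claim
and (\ref{eq:count}), the $N_{r}$-norms of all terms involving $c_{m}$ add up to
at most
\[
\cut{c_{m}}\sum_{J}r^{m-|J|}N_{r}(g)^{|J|}(1-r^{-2})^{-2|J|}=\cut{c_{m}}R^{m}.
\]
This proves (\ref{eq:comp}).

For (\ref{eq:eval}), expand $Y_{w}^{f}$ as a sum over all diagrams. In each
diagram, select the groups whose component contains a singleton. A pair from any
other component cannot pass over a selected group. Indeed, it would then pass
over the whole component of that group, including a singleton. Thus a diagram
amounts to an open diagram on the selected groups, together with a diagram
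without singletons in each gap. The latter diagrams sum to the moments of the
gaps. Therefore the sums over open diagrams solve the system (\ref{eq:app})
evaluated at $Y^{f}$, and they must equal $A_{w}(Y^{f})$.
\end{proof}

The proof bounds $c\circ f$ term by term as a power series in $f-\one$. In
particular, $c\circ f$ is holomorphic in $(c,f)$ for $c\in\E_{4}$ and
$N_{2}(f-\one)<1$, with values in $\E_{2}$.

\section{Proof of the Main Result}

Until Theorem 3.4 we fix a standard $\kappa$ such that $\cut{\kappa_{m}}\leq1$ for
all $m\geq3$. For $t\in\mathbb{C}$, put
\[
\kappa^{t}(i)=0,\qquad\kappa^{t}(w)=t^{|w|-2}\kappa(w)\quad(|w|\geq2),
\qquad\Gamma_{t}=\Gamma^{\kappa^{t}}.
\]
Thus $\kappa^{0}$ is the cumulant function of $s$. On rooted tensors, $\Gamma_{t}$
acts on the non-root legs. No constant below depends on $d$ or on $\kappa$.

Our first task is to invert $\Gamma_{t}$. A \emph{move} is a triple of integers
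$(p,a,b)$ with $p\geq0$, $a,b\geq1$ and $a+b\geq3$. It applies to a tensor $c$ of
degree $m\geq p+a$, and produces the tensor of degree $m+b-a$ given by
\[
(i,ywz)\mapsto\sum_{|v|=a}c(i,yvz)\,\kappa^{t}(vw^{*}),\qquad|y|=p,\quad|w|=b.
\]
By Lemma 2.2, the move multiplies the cut norm by at most $|t|^{a+b-2}$. A move
$(p,a,b)$ followed immediately by $(p^{\prime},a^{\prime},b^{\prime})$ is called a
\emph{descent} if $p^{\prime}+a^{\prime}\leq p$. This means that the second move
acts entirely to the left of the legs created by the first.

In (\ref{eq:gram}), the factors with $|v_{j}|=|w_{j}|=1$ act as the identity. The
other factors are moves on disjoint sets of legs, and we may perform them from
right to left. Consequently, $\Gamma_{t}$ is the sum of all finite sequences of
moves in which every consecutive pair is a descent. Define $\Lambda_{t}$ as the
sum of all finite sequences of moves with no descent, a sequence of length $l$
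being taken with the sign $(-1)^{l}$. Both sums include the empty sequence.

\begin{lem}
Given $r\geq1$ and $\theta>1$, there exists $\delta=\delta(r,\theta)>0$ with the
following property. For $|t|<\delta$, the operators $\Gamma_{t}$ and $\Lambda_{t}$
map $\E_{r\theta}$ into $\E_{r}$ with norm at most $2$, they depend
holomorphically on $t$, and
\[
\Gamma_{t}\Lambda_{t}c=\Lambda_{t}\Gamma_{t}c=c,\qquad c\in\E_{r\theta^{2}}.
\]
The same is true with $\F$ in place of $\E$.
\end{lem}

\begin{proof}
Take $t$ so small that
\[
\eta=\frac{\theta}{\theta-1}\sum_{\substack{a,b\geq1\\ a+b\geq3}}
|t|^{a+b-2}(r\theta)^{b-1}\leq\min\Bigl\{\frac{1}{2},\,\theta-1\Bigr\}.
\]
Consider a tensor of degree $m$ and cut norm one. In a term of $\Gamma_{t}$, each
of its $m$ legs is the leftmost leg of at most one move. The $N_{r}$-norms of
these terms therefore add up to at most $r^{m}(1+\eta)^{m}\leq(r\theta)^{m}$.

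Next let $(p_{j},a_{j},b_{j})$, $1\leq j\leq l$, be a sequence with no descent.
Set $p_{0}=0$ and $g_{j}=p_{j}+a_{j}-p_{j-1}-1$. Then $g_{j}\geq0$, and the triples
$(g_{j},a_{j},b_{j})$ determine the sequence. The final degree is
$m^{\prime}=m+\sum_{j}(b_{j}-a_{j})$, and $p_{l}\leq m^{\prime}$. Hence
\[
\sum_{j}g_{j}=p_{l}+\sum_{j}(a_{j}-1)\leq m+\sum_{j}(b_{j}-1).
\]
The right side also bounds $m^{\prime}$, so
\[
r^{m^{\prime}}\prod_{j}|t|^{a_{j}+b_{j}-2}\leq(r\theta)^{m}
\prod_{j}|t|^{a_{j}+b_{j}-2}(r\theta)^{b_{j}-1}\theta^{-g_{j}}.
\]
Summation over the triples and over $l$ gives at most
$(r\theta)^{m}\sum_{l}\eta^{l}\leq2(r\theta)^{m}$. This proves the bounds and the
holomorphy.

Decrease $\delta$ so that these estimates also hold with $r\theta$ in place of
$r$. Then the double series for $\Gamma_{t}\Lambda_{t}c$ converges absolutely. A
sequence of moves occurs in it once for each way of splitting it into an initial
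part with no descent and a final part with only descents. If a nonempty sequence
has such a splitting, then it has exactly two, and the lengths of their initial
parts differ by one. The two terms cancel, as in \cite{CSV}, and only the empty
sequence survives. The same argument applies to $\Lambda_{t}\Gamma_{t}c$.
\end{proof}

We can now construct the change of variables.

\begin{prop}
There exist an absolute constant $t_{1}>0$ and a holomorphic map
$t\mapsto f^{t}\in\E_{2}$ on $|t|<t_{1}$, with $f^{0}=\one$ and
$N_{2}(f^{t}-\one)\leq1/2$, such that
\begin{enumerate}
\item $f_{m}^{t}$ vanishes to order at least $m-1$ at $t=0$;
\item the tuple $Y^{t}=Y^{f^{t}}$ has free cumulants $\kappa^{t}$;
\item $Y^{t}$ is selfadjoint when $t$ is real.
\end{enumerate}
\end{prop}

\begin{proof}
Let $b^{t}$ vanish in degree one, and let
\[
b^{t}(i,w)=\frac{1}{m+1}\frac{d}{dt}\kappa^{t}(iw^{*})
=\frac{m-1}{m+1}\,t^{m-2}\kappa(iw^{*}),\qquad|w|=m\geq2.
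\]
For $|t|\leq1/16$ we have $N_{8}(b^{t})\leq128$. By Lemma 3.1, the function
$c^{t}=\Lambda_{t}b^{t}$ is holomorphic on a disk of absolute radius, where it
satisfies $N_{4}(c^{t})\leq256$ and $\Gamma_{t}c^{t}=b^{t}$. Consider the equation
\begin{equation}
\frac{d}{dt}f^{t}=c^{t}\circ f^{t},\qquad f^{0}=\one,\label{eq:ode}
\end{equation}
in $\E_{2}$. By Lemma 2.3, its right side is holomorphic and bounded by $256$ for
$N_{2}(f-\one)<1$. The Cauchy estimates give an absolute Lipschitz constant for
$N_{2}(f-\one)\leq1/2$. Hence the Picard iterates stay in this smaller ball and
converge to a holomorphic solution on a disk $|t|<t_{1}$ of absolute radius.

A move raises the degree by $b-a\leq a+b-2$ and carries the factor $t^{a+b-2}$.
So $c_{m}^{t}$, like $b_{m}^{t}$, vanishes to order at least $m-2$. Suppose that a
Picard iterate $f$ satisfies (1). A term of $c^{t}\circ f$ of degree $n$ which
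involves $c_{m}^{t},f_{n_{1}},\ldots,f_{n_{m}}$ then vanishes to order at least
\[
m-2+\sum_{j}(n_{j}-1)=\sum_{j}n_{j}-2\geq n-2.
\]
After integration, the next iterate satisfies (1). This proves (1).

Let $\sigma^{t}$ be the cumulant function of $Y^{t}$. The cumulants of a trace are
multilinear and invariant under rotation. Thus Lemma 2.1 and (\ref{eq:eval}) give
\begin{equation}
\frac{d}{dt}\sigma^{t}(w)
=\sum_{w=yiz}\tau\Bigl(\frac{dY_{i}^{t}}{dt}\,A_{zy}(Y^{t})\Bigr)
=\sum_{w=yiz}\,\sum_{m}\bigl(\Gamma^{\sigma^{t}}c_{m}^{t}\bigr)(i,(zy)^{*}),\label{eq:evol}
\end{equation}
where $A$ refers to the law of $Y^{t}$. Since $\Gamma_{t}c^{t}=b^{t}$ and
$\kappa$ is cyclic, the first and last members of (\ref{eq:evol}) are also equal
when $\sigma^{t}$ is replaced by $\kappa^{t}$. In both cases the series in $m$
converges locally uniformly in $t$, and each of its terms is a polynomial in the
cumulants with holomorphic coefficients. Suppose that
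$\sigma^{t}(w)-\kappa^{t}(w)$ vanishes to order at least $N$ at $t=0$ for every
$w$. This is true for $N=1$. Subtracting the two equations shows that it is then
true for $N+1$. Hence $\sigma^{t}=\kappa^{t}$, which is (2).

Finally, put $(Jf)(i,w)=\overline{f(i,w^{*})}$. Since $\kappa$ is cyclic and
Hermitian, we have $Jb^{\bar{t}}=b^{t}$, and (\ref{eq:gram}) shows that
$J\Gamma_{\bar{t}}J=\Gamma_{t}$. The injectivity of $\Gamma_{t}$ gives
$Jc^{\bar{t}}=c^{t}$. The mirror image of an open diagram is open, so
$J(c\circ f)=Jc\circ Jf$. Thus $Jf^{\bar{t}}$ solves (\ref{eq:ode}) as well, and
it equals $f^{t}$. Since $(Y_{i}^{f})^{*}=Y_{i}^{Jf}$, we obtain (3).
\end{proof}

From now on $A_{w}^{t}$ denotes the Appell polynomial of $\kappa^{t}$, evaluated
at $Y^{t}$. The next result represents a linear functional by an element of the
algebra generated by $Y^{t}$. It will provide the inverse change of variables,
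the conjugate variables, and the c-free densities.

\begin{prop}
For $r\in(1,2]$ there exists $t(r)\in(0,t_{1})$ such that, for $|t|<t(r)$, there
are bounded linear maps $Z_{t}:\F_{r}\rightarrow\Sd$, holomorphic in $t$, with the
following properties. The element $Z_{t}u$ is a norm limit of polynomials in
$Y^{t}$,
\[
\tau\bigl((Z_{t}u)A_{w^{*}}^{t}\bigr)=u(w)\quad\text{for every word }w,
\]
and $\Vert Z_{t}u-W(u)\Vert\leq C_{r}|t|\,N_{r}(u)$.
\end{prop}

\begin{proof}
Let $\theta=r^{1/3}$. The Schwarz lemma gives
$N_{\theta}(f^{t}-\one)\leq N_{2}(f^{t}-\one)\leq C|t|$. For small $t$, Lemmas 2.3
and 3.1 therefore show that
\[
N_{\theta}\bigl((\Lambda_{t}u)\circ f^{t}\bigr)\leq N_{\theta^{2}}(\Lambda_{t}u)\leq2N_{r}(u).
\]
Define $Z_{t}u=W((\Lambda_{t}u)\circ f^{t})$. By (\ref{eq:eval}), this is the norm
convergent series
\[
\sum_{m}\sum_{|v|=m}(\Lambda_{t}u)(v)A_{v}^{t}.
\]
Lemma 2.1 gives $\tau((Z_{t}u)A_{w^{*}}^{t})=(\Gamma_{t}\Lambda_{t}u)(w)=u(w)$. The
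maps $Z_{t}$ are holomorphic in $t$, their norms are at most $C_{r}$, and
$Z_{0}=W$. The last assertion follows from the Schwarz lemma.
\end{proof}

\begin{thm}
There exists an absolute constant $\varepsilon_{0}>0$ with the following
property. Let $d\geq1$ and $0<\varepsilon\leq\varepsilon_{0}$, and let $\kappa$ be
standard with
\begin{equation}
\cut{\kappa_{m}}\leq\varepsilon^{m-2},\qquad m\geq3.\label{eq:small}
\end{equation}
Then $\kappa$ is the cumulant function of a selfadjoint tuple $Y$ which generates
the $C^{*}$-algebra $\Sd$ and satisfies
\[
\Bigl\Vert\sum_{i}a_{i}(Y_{i}-s_{i})\Bigr\Vert\leq C\varepsilon|a|,\qquad a\in\mathbb{C}^{d}.
\]
\end{thm}

\begin{proof}
Apply Proposition 3.2 to the tensors $\varepsilon^{2-m}\kappa_{m}$, and take
$Y=Y^{\varepsilon}$. The estimate follows from (\ref{eq:Yf}) and the Schwarz
lemma. It remains to prove that each $s_{i}$ lies in the closed algebra generated
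by $Y^{t}$ when $|t|$ is below an absolute constant.

Fix $i$, and put $u^{t}(w)=\tau(s_{i}A_{w^{*}}^{t})$. Then $u_{0}^{t}=0$. Lemma 2.3
with $r=2$ gives $\Vert\sum_{w}c(w)A_{w}^{t}\Vert\leq C4^{m}|c|$ for every tensor
$c$ of order $m$. By duality, $|u_{m}^{t}|\leq C4^{m}$. Only the open diagrams with
exactly one singleton contribute to $u_{m}^{t}$. Such a diagram is connected, so
it has at least $m-1$ pairs, and its group sizes satisfy
$\sum_{j}(n_{j}-1)\geq m-1$. By Proposition 3.2(1), $u_{m}^{t}$ vanishes to order
at least $m-1$. The Schwarz lemma now yields
\[
|u_{m}^{t}|\leq C4^{m}(|t|/t_{1})^{m-1},\qquad m\geq1.
\]
Thus $t\mapsto u^{t}\in\F_{2}$ is holomorphic for $|t|<t_{1}/16$.

The function $E(t)=s_{i}-Z_{t}u^{t}$ is therefore holomorphic on a disk of
absolute radius. It satisfies $\tau(E(t)A_{w}^{t})=0$ for all $w$, and hence
$\tau(E(t)Y_{w}^{t})=0$ for all $w$. If $E$ were not identically zero, its first
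nonzero Taylor coefficient $E_{0}$ would satisfy $\tau(E_{0}s_{w})=0$ for all $w$.
This is impossible because $\tau$ is faithful on $\Sd$. So $s_{i}=Z_{t}u^{t}$, and
Proposition 3.3 completes the proof.
\end{proof}

Note that the positivity of the law is a conclusion of Theorem 3.4, not a
hypothesis. For $d=1$, positivity of this kind underlies the failure of the free
Cram\'{e}r theorem in \cite{BV}.

We next verify (\ref{eq:small}) for free sums. For a selfadjoint tuple $X$, write
\[
\ell(X)=\Vert X_{1}^{2}+\cdots+X_{d}^{2}\Vert^{1/2}.
\]

\begin{lem}
Let $X^{(1)},\ldots,X^{(n)}$ be free, centered, selfadjoint $d$-tuples in a
tracial $W^{*}$-probability space, with $\ell(X^{(k)})\leq\rho$ for all $k$. If
their sum has identity covariance, then its cumulants satisfy
\[
\cut{\kappa_{m}}\leq16^{m}\rho^{m-2}\leq(16^{3}\rho)^{m-2},\qquad m\geq3.
\]
\end{lem}

\begin{proof}
Let $Q_{k}$ be the covariance matrix of $X^{(k)}$, so that $\sum_{k}Q_{k}=1$. We
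let $Q_{k}^{1/2}$ act on the first leg of a tensor. Fix $k$, write $X=X^{(k)}$, and
define $T_{j}\xi=\sum_{w}\xi(w)X_{w}\in L^{2}(\tau)$ for tensors $\xi$ of order
$j\geq0$. Since $\tau$ is a trace, we have
\[
\Bigl\Vert\sum_{i}y_{i}X_{i}\Bigr\Vert_{L^{2}}^{2}\leq\rho^{2}\sum_{i}\Vert y_{i}\Vert_{L^{2}}^{2}.
\]
Induction gives $\Vert T_{j}\Vert\leq\rho^{j}$, and
$\Vert T_{j}\xi\Vert_{L^{2}}\leq\rho^{j-1}|Q_{k}^{1/2}\xi|$ for $j\geq1$.

Fix $1\leq a<m$ and tensors $\xi,\zeta$ of orders $a$ and $m-a$. For a noncrossing
partition $\pi$ of $\{1,\ldots,m\}$, let $\tau_{\pi}(w)$ be the product of the
moments of $X$ over the blocks of $\pi$. Sort the legs of $\xi$ and $\zeta$ by
blocks, and consider the vectors
\[
\Bigl(\bigotimes_{V\in\pi}T_{|V\cap[1,a]|}\Bigr)\xi\qquad\text{and}\qquad
\Bigl(\bigotimes_{V\in\pi}T_{|V\cap(a,m]|}\Bigr)\zeta.
\]
Their norms are at most $\rho^{a-1}|Q_{k}^{1/2}\xi|$ and
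$\rho^{m-a-1}|Q_{k}^{1/2}\zeta|$. Pairing them by the tensor power of the form
$(y,z)\mapsto\tau(yz)$, we obtain
\[
\Bigl|\sum_{v,w}\xi(v)\zeta(w)\tau_{\pi}(vw)\Bigr|
\leq\rho^{m-2}|Q_{k}^{1/2}\xi|\,|Q_{k}^{1/2}\zeta|.
\]
There are at most $4^{m}$ noncrossing partitions, and their M\"{o}bius function
is bounded by $4^{m}$. The same inequality thus holds for the $m$th cumulant of
$X^{(k)}$, with an extra factor $16^{m}$. Cumulants of free tuples add, and
\[
\sum_{k}|Q_{k}^{1/2}\xi|\,|Q_{k}^{1/2}\zeta|\leq|\xi|\,|\zeta|
\]
by the Cauchy--Schwarz inequality. This bounds $\kappa_{m}[I]$ for $I=[1,a]$. By
cyclicity, the bound holds for every arc.
\end{proof}

The superconvergence theorem is now within reach.

\begin{thm}
There exist absolute constants $\rho_{0},C>0$ with the following property. Let
$d,n\geq1$, and let $X^{(1)},\ldots,X^{(n)}$ be free, centered, selfadjoint
$d$-tuples in a tracial $W^{*}$-probability space. Suppose that
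$S=X^{(1)}+\cdots+X^{(n)}$ has identity covariance, and that
\[
\rho=\max_{1\leq k\leq n}\ell(X^{(k)})\leq\rho_{0}.
\]
Then $C^{*}(S)$ is generated by a free semicircular system
$s_{1}^{\prime},\ldots,s_{d}^{\prime}$ with mean zero and variance one, such that
\[
\Bigl\Vert\sum_{i}a_{i}(S_{i}-s_{i}^{\prime})\Bigr\Vert\leq C\rho|a|,\qquad a\in\mathbb{C}^{d}.
\]
In particular, there are trace-preserving isomorphisms
\[
C^{*}(S)\cong\Sd\qquad\text{and}\qquad W^{*}(S)\cong L(\mathbb{F}_{d}).
\]
\end{thm}

\begin{proof}
Take $\rho_{0}=16^{-3}\varepsilon_{0}$. Lemma 3.5 and Theorem 3.4 give a
generating tuple $Y$ of $\Sd$ with the same law as $S$. Both traces are faithful,
so $Y_{i}\mapsto S_{i}$ extends to trace-preserving isomorphisms of the generated
$C^{*}$-algebras and von Neumann algebras. Let $s^{\prime}$ be the image of $s$.
\end{proof}

For identically distributed summands, one analytic curve serves for all $n$.

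\begin{cor}
Let $X$ be a centered selfadjoint $d$-tuple with identity covariance in a tracial
$W^{*}$-probability space, and let $S_{n}$ be $n^{-1/2}$ times the sum of $n$ free
copies of $X$. There exist $d$-tuples $P_{j}$ of polynomials of degree at most
$j+1$ such that, for every $n\geq C\ell(X)^{2}$, the series
\[
Y^{(n)}=s+\sum_{j\geq1}n^{-j/2}P_{j}(s)
\]
converges in norm to a selfadjoint tuple which generates $\Sd$ and has the same
law as $S_{n}$.
\end{cor}

\begin{proof}
Let $\kappa$ be the cumulant function of $X$, and put $L=16^{3}\ell(X)$. By Lemma
3.5 with one summand, Proposition 3.2 applies to the tensors $L^{2-m}\kappa_{m}$.
The cumulants of $S_{n}$ are $n^{1-m/2}\kappa_{m}$, so we take $Y^{(n)}=Y^{t}$ with
$t=L/\sqrt{n}$. This tuple generates $\Sd$ by the proof of Theorem 3.4. The series
is the Taylor expansion of $Y^{t}$, and the bound on the degrees is Proposition
3.2(1).
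\end{proof}

Equation (\ref{eq:ode}) determines the $P_{j}$ recursively. For instance,
\[
(P_{1})_{i}=\frac{1}{3}\sum_{j,k}\tau(X_{i}X_{k}X_{j})(x_{j}x_{k}-\delta_{jk}).
\]
The argument also covers free compressions. If $p$ is a nonzero projection free
from $X$, then $\tau(p)^{-1/2}pXp$ has cumulants $\tau(p)^{m/2-1}\kappa_{m}$ in the
compressed space \cite[Lecture 14]{NS}. Hence $pX_{1}p,\ldots,pX_{d}p$ generate a
copy of $L(\mathbb{F}_{d})$ whenever $\tau(p)^{-1}\geq C\ell(X)^{2}$.

\begin{rem}
The number of summands in Corollary 3.7 is optimal up to the constant, in every
dimension. The algebra $\Sd$ embeds in $C_{r}^{*}(\mathbb{F}_{d})$, so it has no
nontrivial projections \cite{PV}. Let $X$ be a real orthonormal basis of the
centered functions on a uniform probability space with $d+1$ points. Then
$\ell(X)^{2}=d$. The algebra $C^{*}(S_{n})$ contains the sum of $n$ free
projections of trace $\alpha=1/(d+1)$. For $n\leq d$, this free binomial variable
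has an atom of mass $1-n\alpha$ at zero. The rest of its spectrum is bounded
below by $(\sqrt{1-\alpha}-\sqrt{(n-1)\alpha})^{2}>0$. So $C^{*}(S_{n})$ has a
nontrivial projection for every $n\leq\ell(X)^{2}$.
\end{rem}

\section{Application to Free Entropy and $q$-Gaussian Algebras}

Recall from \cite{V5} that $\xi_{1},\ldots,\xi_{d}\in L^{2}(W^{*}(Y))$ are
\emph{conjugate variables} of a selfadjoint tuple $Y$ if
\[
\tau(\xi_{i}Y_{w})=\sum_{w=yiz}\tau(Y_{y})\tau(Y_{z})
\]
for all $i$ and $w$. The free Fisher information is then
$\Phi^{*}(Y)=\sum_{i}\Vert\xi_{i}\Vert_{L^{2}}^{2}$. When
$\sum_{i}\tau(Y_{i}^{2})=d$, the non-microstates free entropy satisfies
\cite[Section 7]{V5}
\begin{equation}
\frac{d}{2}\log\frac{2\pi e\,d}{\Phi^{*}(Y)}\leq\chi^{*}(Y)\leq\frac{d}{2}\log(2\pi e).\label{eq:stam}
\end{equation}
The following result needs no assumption on the Fisher information of the
summands; compare \cite{FN,CFM}.

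\begin{cor}
Under the hypotheses of Theorem 3.6, and after decreasing $\rho_{0}$ if necessary,
the sum $S$ has conjugate variables $\xi_{i}\in C^{*}(S)$ with
$\Vert\xi_{i}-S_{i}\Vert\leq C\rho$. Moreover,
\[
0\leq\Phi^{*}(S)-d\leq Cd\rho^{2}\qquad\text{and}\qquad
0\leq\frac{d}{2}\log(2\pi e)-\chi^{*}(S)\leq Cd\rho^{2}.
\]
\end{cor}

\begin{proof}
Identify $S$ with $Y^{t}$, where $t=16^{3}\rho$. Let $u$ be the indicator function
of the one-letter word $i$, and put $\xi_{i}=Z_{t}u$. By (\ref{eq:app}), the
relations $\tau(\xi_{i}A_{w^{*}}^{t})=u(w)$ say precisely that $\xi_{i}$ is the
$i$th conjugate variable. Since $W(u)=s_{i}$, both $\xi_{i}$ and $S_{i}$ are within
$C\rho$ of $s_{i}$. The identity $\tau(\xi_{i}S_{i})=1$ gives
\[
\Phi^{*}(S)-d=\sum_{i}\Vert\xi_{i}-S_{i}\Vert_{L^{2}}^{2},
\]
and (\ref{eq:stam}) gives the last assertion.
\end{proof}

The microstates free entropy $\chi$ converges as well. This includes the case in
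which $X$ has no matricial microstates at all.

\begin{cor}
For a fixed tuple $X$ as in Corollary 3.7, we have
\[
\chi(S_{n})=\frac{d}{2}\log(2\pi e)+O(1/n),\qquad n\rightarrow\infty.
\]
\end{cor}

\begin{proof}
Give noncommutative power series the norm
$\Vert\sum a_{w}x_{w}\Vert_{R}=\sum|a_{w}|R^{|w|}$, with $R$ large and fixed. We use
Voiculescu's change of variables formula \cite[Proposition 3.5]{V2} in the
following case. If a selfadjoint tuple $F$ of power series is sufficiently close
to $(x_{1},\ldots,x_{d})$ in this norm, then it has a power series inverse, and
\[
\chi(F(s))=\chi(s)+(\mathrm{Tr}\otimes\tau\otimes\tau)\log|\partial F(s)|.
\]
Here $\partial F$ is the matrix of free difference quotients of $F$.

The Appell polynomials $U_{w}$ of $s$ obey the recursion
$U_{ijw}=x_{i}U_{jw}-\delta_{ij}U_{w}$, so $\Vert U_{w}\Vert_{R}\leq(R+1)^{|w|}$.
Let $f^{t}$ be the curve used in Corollary 3.7. Proposition 3.2 and the Schwarz
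lemma give
\[
\sum_{|w|=m}|f^{t}(i,w)|\leq d^{m/2}(|t|/t_{1})^{m-1},\qquad m\geq2.
\]
Hence $F_{i}^{t}=\sum_{w}f^{t}(i,w)U_{w}$ is holomorphic near $t=0$ in the norm
$\Vert\cdot\Vert_{R}$, with $F_{i}^{0}=x_{i}$ and $F^{t}(s)=Y^{t}$. It follows that
$\chi(Y^{t})$ is a real analytic function of the real variable $t$ near zero. It
has a maximum at zero, because $s$ maximizes $\chi$ among tuples with the same
second moments \cite{V2}. Therefore $\chi(Y^{t})=\chi(s)+O(t^{2})$, and
$\chi(s)=\frac{d}{2}\log(2\pi e)$.
\end{proof}

Theorem 3.4 is not restricted to sums. For $-1<q<1$, the $q$-Gaussian $d$-tuple of
\cite{BSq} has moments $\sum_{\pi}q^{\mathrm{cr}(\pi)}\delta_{\pi}(w)$. Here $\pi$
runs over all pairings, $\mathrm{cr}(\pi)$ is the number of crossings, and
$\delta_{\pi}(w)$ is $1$ if paired letters of $w$ agree and $0$ otherwise. It was
shown in \cite{GS} that this tuple generates $\Sd$ when $|q|$ is below a threshold
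depending on $d$. We obtain a threshold of order $d^{-1/2}$.

\begin{cor}
There exists an absolute constant $c>0$ such that, for $|q|\leq c/\sqrt{d}$, the
$q$-Gaussian $C^{*}$-algebra and von Neumann algebra on $d$ generators are
isomorphic to $\Sd$ and $L(\mathbb{F}_{d})$, respectively.
\end{cor}

\begin{proof}
The weight of a pairing factors over the connected components of its crossing
graph, and these components form a noncrossing partition. So the odd cumulants
vanish, and $\kappa_{2k}$ is the sum of $q^{\mathrm{cr}(\pi)}\delta_{\pi}$ over the
connected pairings of $2k$ points. A connected pairing has at least $k-1$
crossings. It also has $j\geq1$ pairs joining any given nonempty proper arc $I$
to its complement, and then
$\Vert\delta_{\pi}[I]\Vert=d^{(k-j)/2}\leq d^{(k-1)/2}$. A $q$-Gaussian variable
with $q=1/2$ has norm $\sqrt{8}$, so $\sum_{\pi}2^{-\mathrm{cr}(\pi)}\leq8^{k}$. For
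$|q|\leq1/2$ and $k\geq2$, we conclude that
\[
\cut{\kappa_{2k}}\leq8^{k}\bigl(2|q|\sqrt{d}\bigr)^{k-1}\leq\bigl(128|q|\sqrt{d}\bigr)^{k-1}.
\]
Now apply Theorem 3.4.
\end{proof}

\section{C-free Sums}

Let $\mathcal{A}$ be a $C^{*}$-algebra with two states $\varphi$ and $\tau$, of
which $\tau$ is tracial. For a $d$-tuple $X$ in $\mathcal{A}$, form the following
series in noncommuting variables $z_{1},\ldots,z_{d}$:
\[
M=\sum_{w}\tau(X_{w})z_{w},\qquad M^{\varphi}=\sum_{w}\varphi(X_{w})z_{w},\qquad y_{i}=z_{i}M.
\]
The generating series $R$ of the free cumulants $\kappa$ and the generating
series $R^{\mathrm{c}}$ of the c-free cumulants $\kappa^{\mathrm{c}}$ are determined
by
\begin{equation}
M=1+R(y),\qquad M^{\varphi}=1+R^{\mathrm{c}}(y)M^{-1}M^{\varphi}.\label{eq:cfree}
\end{equation}
Both kinds of cumulants grow at most exponentially in $|w|$. Both are additive
for c-free tuples, which are in particular free with respect to $\tau$
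\cite{BLS}. For $d=1$, the function $zR^{\mathrm{c}}(1/z)$ is the transform
$\Phi_{(\mu,\nu)}(z)$ of \cite{Wang}.

If $A$ refers to the $\tau$-law of $X$, then (\ref{eq:app}) says that
$M^{\varphi}=M\sum_{w}\varphi(A_{w}(X))y_{w}$. Substituting this into
(\ref{eq:cfree}), and using that the substitution $z\mapsto y$ is invertible, we
obtain the identity (compare \cite{AppellIII})
\begin{equation}
\sum_{w}\varphi(A_{w}(X))\,y_{w}=\bigl(1-R^{\mathrm{c}}(y)+R(y)\bigr)^{-1}.\label{eq:capp}
\end{equation}

Suppose now that $X$ is selfadjoint, with $\varphi(X_{i})=\tau(X_{i})=0$ and
$\tau(X_{i}X_{j})=\delta_{ij}$. Define a tensor of order two by
\[
B(ij)=\varphi(X_{j}X_{i})-\delta_{ij}.
\]
Let $S_{n}$ be $n^{-1/2}$ times the sum of $n$ c-free copies of $X$. Corollary 3.7,
applied in the GNS representation of $\tau$, realizes the $\tau$-law of $S_{n}$ by a
generating tuple $Y^{(n)}$ of $\Sd$. We show that the $\varphi$-law acquires a
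density in this algebra.

\begin{thm}
Assume that $|B|<1$. For all sufficiently large $n$, there exists $h_{n}\in\Sd$
such that
\[
\varphi(P(S_{n}))=\tau\bigl(h_{n}P(Y^{(n)})\bigr)
\]
for every noncommutative polynomial $P$. Moreover,
\[
\Bigl\Vert h_{n}-\sum_{j\geq0}W(B^{\otimes j})\Bigr\Vert=O(n^{-1/2}),\qquad n\rightarrow\infty.
\]
If $|B|\geq1$, then no such sequence $h_{n}$ is bounded in $L^{2}(\tau)$.
\end{thm}

\begin{proof}
Let $D^{n}(w)$ be the difference between the c-free and the free cumulant of $S_{n}$
at the word $w^{*}$. Then $D^{n}$ vanishes in orders zero and one, and
$D_{2}^{n}=B$. For $m\geq3$ we have $|D_{m}^{n}|\leq n^{1-m/2}K^{m}$, where $K$ depends
only on $X$. Put $u^{n}(w)=\varphi(A_{w^{*}}(S_{n}))$, where $A$ refers to the
$\tau$-law of $S_{n}$. By (\ref{eq:capp}),
\[
u^{n}=\sum_{j\geq0}(D^{n})^{\otimes j}.
\]

Suppose that $|B|<1$, and choose $r\in(1,2]$ with $r^{2}|B|<1$. The space $\F_{r}$
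is a Banach algebra under the tensor product. We have $N_{r}(B)<1$ and
$N_{r}(D^{n}-B)=O(n^{-1/2})$. Consequently,
\[
N_{r}\Bigl(u^{n}-\sum_{j\geq0}B^{\otimes j}\Bigr)=O(n^{-1/2}).
\]
Recall that $Y^{(n)}=Y^{t}$ with $t=L/\sqrt{n}$. For large $n$ we may define
$h_{n}=Z_{t}u^{n}$. Proposition 3.3 gives the required identity for the Appell
polynomials, which span all polynomials. It also gives the norm estimate.

For arbitrary $B$, the tensor $u_{2j}^{n}$ tends to $B^{\otimes j}$, and
$A_{w}(Y^{(n)})$ tends to $U_{w}(s)$ in norm. If the $h_{n}$ were bounded in
$L^{2}(\tau)$, a weak cluster point would have the orthogonal components
$W(B^{\otimes j})$, $j\geq0$. Then $\sum_{j}|B|^{2j}<\infty$, which forces $|B|<1$.
\end{proof}

For $d=1$ and $\varphi(X^{2})=\alpha^{2}\in(0,2)$, the limit of $h_{n}$ is
$\alpha^{2}/(\alpha^{4}-(\alpha^{2}-1)s^{2})$. This is the density of the c-free
Gaussian law of \cite[Theorem 4.3]{BLS} relative to the semicircle law. For
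bounded summands with $|B|<1$, Theorem 5.1 thus strengthens the weak convergence
in the central limit theorem of \cite{BLS,Wang} to norm convergence of densities,
in any number of variables.

\end{document}
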